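\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\NN}{\mathcal N}
\newcommand{\SL}{\mathrm{SL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}
\title[Lyapunov exponents in quasianalytic classes]{Lyapunov exponents and almost reducibility in quasianalytic Denjoy--Carleman classes}
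\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that three basic theorems on analytic one-frequency Schr\"odinger cocycles fail in every nonanalytic Denjoy--Carleman class, quasianalytic or not: continuity of the Lyapunov exponent, its positivity at large coupling, and almost reducibility near constants with a threshold independent of the frequency. The last failure answers a question of Fayad and Krikorian. More precisely, for a generic frequency the Bochi--Ma\~n\'e dichotomy holds in each such class: the exponent is continuous only where it vanishes or the cocycle is uniformly hyperbolic.

The proof prescribes the discriminant of a periodic approximant by a perturbation that is holomorphic in a thin strip. Using Gaussian building blocks and a staircase weight, we also show that for every Liouville frequency, nonuniformly hyperbolic cocycles accumulate at the identity in some quasianalytic class.
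\end{abstract}
\maketitle

\section{Introduction}

Let $\T=\R/\Z$. A frequency $\alpha\in\T$ and a potential $v\in C(\T,\R)$ define the operators
\[
 (H_{\alpha,v,x}u)(j)=u(j+1)+u(j-1)+v(x+j\alpha)u(j),\qquad u\in\ell^2(\Z),\ x\in\T.
\]
We write $\Sigma(\alpha,v)$ for the union of their spectra and $L(\alpha,v-E)$ for the Lyapunov exponent at energy $E$. Three theorems hold at \emph{every} irrational frequency when $v$ is analytic in a fixed strip. The exponent is continuous \cite{BJ,JKS}. If $v$ is nonconstant, the exponent of $\lambda v$ is positive at all energies for large $\lambda$ \cite{Herman,SS,Bourgain}. If $v$ is small, independently of $\alpha$, the cocycle is almost reducible \cite{HY,YZ}, and so the exponent vanishes on the spectrum.

These statements do not survive in the smooth category. However, the known counterexamples to continuity are made with cutoffs and flat functions, which quasianalytic classes do not contain. One may therefore hope that quasianalyticity is the property that really matters. For the third theorem, Fayad and Krikorian raised the question in their ICM lecture \cite[\S5.1]{FK}: is the semi-local almost reducibility conjecture true in quasianalytic classes? We show that none of the three theorems extends beyond the analytic class. The norm $\|\cdot\|_M$ is recalled in Definition~\ref{def:weight}.

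\begin{theorem}\label{thm:intro}
Let $C^M$ be any nonanalytic Denjoy--Carleman class. For every $\alpha$ in a dense $G_\delta$ set of irrational numbers, the following hold.
\begin{enumerate}
\item Let $v(x)=2\lambda\cos2\pi x$ with $\lambda>1$, so that $L(\alpha,v-E)\ge\log\lambda$. For every $E\in\Sigma(\alpha,v)$ there are real-analytic $v_n$ with $\|v_n-v\|_M\to0$ and $L(\alpha,v_n-E)=0$.
\item There is a nonconstant $v\in C^M$ such that, for every integer $\lambda\geq1$, the exponent $L(\alpha,\lambda v-E)$ vanishes on a dense subset of $\Sigma(\alpha,\lambda v)$.
\item For every $E\in[-2,2]$ there are real-analytic $v_n$ with $\|v_n\|_M\to0$, $E\in\Sigma(\alpha,v_n)$ and $L(\alpha,v_n-E)>0$. These cocycles are not almost reducible, even in the $C^0$ sense.
\end{enumerate}
\end{theorem}

\begin{remark}[Related methods]
Belotto da Silva and Kiro \cite{BK} disproved the Noetherianity of quasianalytic local rings by bringing a cutoff construction into a quasianalytic class. They replace each localized model by an analytic block, using Gaussian smoothing, and accommodate the blocks with a staircase weight. Sections~\ref{sec:stair} and~\ref{sec:liouville} apply this idea to cocycles. Their division theorem works in thin complex neighbourhoods at two scales, so that a gain can absorb the loss caused by complex continuation. Section~\ref{sec:blocks} produces blocks by a loosely analogous comparison, and these blocks are small in every nonanalytic class. No theorem of \cite{BK} is used.
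\end{remark}

\subsection{Subcritical and supercritical potentials}
Theorem~\ref{thm:intro} follows from a density theorem, which we now prepare to state.

\subsubsection{Spaces of potentials}
Let $C^\omega_h$ be the space of $1$-periodic functions that are real on $\R$, holomorphic for $|\Im z|<h$ and continuous for $|\Im z|\le h$. Its supremum norm is $\|\cdot\|_h$.

\begin{definition}\label{def:weight}
A \emph{weight} is a nondecreasing logarithmically convex sequence $M$ with $M_0=1$. Put
\[
 \|v\|_M=\sup_{k\ge0}\frac{\|v^{(k)}\|_\infty}{k!\,M_k}.
\]
The class $C^M$ consists of the functions for which this norm is finite after $M_k$ is replaced by $B^kM_k$ for some $B$. It is \emph{nonanalytic} if $M_k^{1/k}\to\infty$, and \emph{quasianalytic} if $\sum_k M_{k-1}/(kM_k)=\infty$.
\end{definition}

\begin{definition}
A Fr\'echet space $\X$, continuously embedded in $C(\T,\R)$, is \emph{admissible} if every $C^\omega_h$, $h>0$, embeds continuously in $\X$ and the trigonometric polynomials are dense in $\X$.
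\end{definition}

The spaces $C^r$, $r=0,1,\dots,\infty$, are admissible. For a nonanalytic weight, Cauchy's inequalities give
\begin{equation}\label{eq:cauchy}
 \|v\|_M\le\frac{\|v\|_h}{h_M(h)},\qquad\text{where } h_M(t)=\inf_{k\ge0}t^kM_k>0 .
\end{equation}
Hence the closure $\X_M\subset C^M$ of the trigonometric polynomials for $\|\cdot\|_M$ is admissible.

\subsubsection{Cocycles}
For $A\in C(\T,\SL_2(\C))$ put $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$ and
\[
 L(\alpha,A)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n(x)\|\,dx .
\]
The cocycle $(\alpha,A)$ is \emph{uniformly hyperbolic} if $\|A_n(x)\|\ge c\Lambda^n$ for all $x$ and $n$, with $c>0$ and $\Lambda>1$. It is \emph{nonuniformly hyperbolic} if $L>0$ and it is not uniformly hyperbolic. A real cocycle is \emph{$C^0$-almost reducible} if some continuous conjugates $B_n(\cdot+\alpha)AB_n^{-1}$ converge uniformly to a constant.

The energy is absorbed in the potential: we set
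\[
 S_v=\begin{pmatrix}-v&-1\\1&0\end{pmatrix},\qquad L(\alpha,v)=L(\alpha,S_v),\qquad
 \NN_\alpha=\{v\in\X:0\in\Sigma(\alpha,v)\}.
\]
For analytic $v$ write $L(\alpha,v,y)=L(\alpha,S_v(\cdot+iy))$. Following Avila \cite{Av15}, a real-analytic $v\in\NN_\alpha$ is \emph{subcritical} if $L(\alpha,v,y)=0$ for all small $|y|$, and \emph{supercritical} if $L(\alpha,v)>0$.

\subsubsection{The density theorem}

\begin{theorem}[Density]\label{thm:density}
Let $\X$ be admissible. There is a dense $G_\delta$ set $\mathcal R$ of irrational numbers such that, for every $\alpha\in\mathcal R$, the subcritical potentials are dense in $\NN_\alpha$, and so are the supercritical ones.
\end{theorem}

\begin{corollary}[Bochi--Ma\~n\'e dichotomy]\label{cor:BM}
Let $\alpha\in\mathcal R$.
\begin{enumerate}
\item The function $L(\alpha,\cdot)$ on $\X$ is continuous at $v$ if and only if $(\alpha,S_v)$ is uniformly hyperbolic or $L(\alpha,v)=0$.
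\item For $v$ in a dense $G_\delta$ subset of $\X$, the function $E\mapsto L(\alpha,v-E)$ vanishes on a dense $G_\delta$ subset of $\Sigma(\alpha,v)$.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thm:density} passes through two rational frequencies. At the first one, $p/q$, we place the energy at the edge of a gap, attained at a single phase. There, moving the phase a distance $h$ off the real axis raises the exponent only by $O(h^2)$. At the second frequency $p'/q'$, the discriminant has period $1/q'$, so its oscillation in the phase gains a factor $e^{-2\pi hq'}$. For small $h$ the linear gain beats the quadratic loss. We can then give the discriminant a prescribed form by a perturbation in $C^\omega_h$ (Proposition~\ref{prop:blocks}). The width $h$ may be tiny, but it is fixed before $q'$ is chosen, so the constant in \eqref{eq:cauchy} does no harm.

\subsubsection{The sharp arithmetic condition}
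The set $\mathcal R$ depends on the class. If the class may instead depend on the frequency, almost reducibility fails at every Liouville number.

\begin{theorem}[Liouville frequencies]\label{thm:liouville}
For every Liouville number $\alpha$ there are a quasianalytic weight $M$ and entire maps $A^{(n)}:\T\to\SL_2(\R)$ such that $\|A^{(n)}-I\|_M\to0$ and each $(\alpha,A^{(n)})$ is nonuniformly hyperbolic.
\end{theorem}

The arithmetic hypothesis is optimal. For Diophantine $\alpha$, all cocycles sufficiently $C^\infty$-close to a constant are almost reducible \cite{CCYZ}. The weight in Theorem~\ref{thm:liouville} is not claimed to be stable under differentiation. Theorem~\ref{thm:intro} applies to all nonanalytic weights, including those that are.

\subsection{Relation to earlier work}
Corollary~\ref{cor:BM}(i) is the analogue of the $C^0$ theorem of Bochi and Ma\~n\'e \cite{Bochi}; see also Furman \cite{Furman}. Wang and You \cite{WY13,WY18} constructed points of discontinuity in $C^r$, $r\le\infty$, for frequencies of bounded type. Ge, Wang, You and Zhao \cite{GWYZ} lowered the regularity threshold to Gevrey order $s>2$. For $s<2$ and Diophantine frequency the exponent is continuous \cite{CGYZ}; see also Klein \cite{Klein}. Liang, Tao and You have since studied how the Gevrey threshold depends on the frequency. To our knowledge, all earlier counterexamples are specially built cocycles in nonquasianalytic classes. Corollary~\ref{cor:BM} reaches every nonanalytic class and determines all the points of discontinuity, among them the supercritical almost Mathieu cocycles. It does not treat Diophantine frequencies. Indeed, for those, Wang and Zhang \cite{WZ} prove positivity of the exponent for large $C^2$ potentials shaped like the cosine.

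The failure of semi-local almost reducibility in smooth and Gevrey classes is reported in \cite[\S5.1]{FK}, with a reference to work of Avila and Krikorian. We have not seen that construction, and the cutoff model of Section~\ref{sec:liouville} may be close to it.

Several ingredients are classical. The smallness of the oscillation of the discriminant generalizes Chambers' formula, as in \cite{JM,Av15}. The picture of a potential well at a rational frequency comes from Helffer and Sj\"ostrand \cite{HS}. It is known that the exponent can be discontinuous at a rational frequency \cite{AJS}. Our lower bounds by convexity are a form of Herman's argument \cite{Herman}. The new step is Proposition~\ref{prop:blocks}.

\subsection*{The appendices}
Two estimates on matrix products use only standard techniques. Their proofs are given in Appendices~\ref{app:slow} and~\ref{app:gauss}.

\section{Cocycles and periodic discriminants}\label{sec:prelim}

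\subsection{Known results}
We use the following facts.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item The exponent $L(\alpha,A)$ is upper semicontinuous in $(\alpha,A)$. Uniform hyperbolicity is an open condition in $(\alpha,A)$. Where it holds, $L$ and the stable and unstable directions are continuous. For holomorphic $A$, the function $y\mapsto L(\alpha,A(\cdot+iy))$ is convex. See \cite{Av15,AJS}.
\item The compact set $\Sigma(\alpha,v)$ depends continuously on $(\alpha,v)\in\T\times C(\T,\R)$ in the Hausdorff metric \cite{AS,Elliott}. The cocycle $(\alpha,S_v)$ is uniformly hyperbolic if and only if $0\notin\Sigma(\alpha,v)$ \cite{Johnson}.
\item For irrational $\alpha$ and real-analytic $v$, the even function $y\mapsto L(\alpha,v,y)$ is piecewise affine, with slopes in $2\pi\Z$. If it equals a positive constant near $0$, then $(\alpha,S_v)$ is uniformly hyperbolic \cite[Theorems 5 and 6]{Av15}.
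\item For irrational $\alpha$ and $h>0$, the potentials with $L(\alpha,v)>0$ are dense in $C^\omega_h$ \cite{Av11}.
\item Let $v$ be real-analytic. The function $(\alpha,E)\mapsto L(\alpha,v-E)$ is continuous at every point with $\alpha$ irrational \cite{BJ}. If it is bounded below by a positive constant on a product of open intervals $I\times I'$, then $\Sigma(\alpha,v)\cap I'$ has empty interior for almost every $\alpha\in I$ \cite{GS}.
\end{enumerate}

\subsection{Discriminants}
Let $\alpha=a/b$ be in lowest terms, with $b\ge1$. The \emph{monodromy} $G_{\alpha,v}(E,x)$ is the $b$-th iterate of $(\alpha,S_{v-E})$ at $x$. Its trace $\Delta_{\alpha,v}(E,x)$ is the \emph{discriminant}, and has period $1/b$ in $x$. A real energy $E$ lies in the spectrum of $H_{\alpha,v,x}$ exactly when $|\Delta_{\alpha,v}(E,x)|\le2$. A function $w$ of period $1/b$ is constant along orbits, so
\begin{equation}\label{eq:shift}
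 \Delta_{\alpha,v+w}(0,x)=\Delta_{\alpha,v}(-w(x),x).
\end{equation}
We write $\varrho(G)$ for the spectral radius of a matrix $G$.

\begin{lemma}\label{lem:derivative}
If $E$ and $x$ are real and $\Delta_{\alpha,v}(E,x)=0$, then
\[
 |\partial_E\Delta_{\alpha,v}(E,x)|\ge\tfrac12\|G_{\alpha,v}(E,x)\|.
\]
\end{lemma}
\begin{proof}
For $j\in\Z/b\Z$ let $S_j$ and $G_j$ be the transfer matrix and the monodromy at $x+j\alpha$. Put $Q_j(u)=\det(u,G_ju)$. These quadratic forms are definite, since $G_j$ is elliptic. They all have the same sign, since $Q_{j+1}(S_ju)=Q_j(u)$. From $\partial_ES_j=-S_je_2e_1^T$ we obtain
\[
 \partial_E\Delta=-\sum_j e_1^TG_je_2=\sum_jQ_j(e_2).
\]
Up to sign, the off-diagonal entries of $G_0$ are $Q_0(e_2)$ and $Q_0(e_1)$. The latter equals $Q_{-1}(e_2)$, because $S_{-1}e_2=-e_1$. Both entries are therefore bounded by $|\partial_E\Delta|$. As $G_0$ has trace $0$ and determinant $1$, the square of each diagonal entry is at most the modulus of their product. So all four entries are bounded by $|\partial_E\Delta|$.
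\end{proof}

Two particular discriminants determine the behaviour at nearby frequencies.

\begin{lemma}[Passing to irrational frequencies]\label{lem:stable}
Let $v\in C^\omega_h$ and $t(x)=\Delta_{a/b,v}(0,x)$. The following hold for all irrational $\alpha$ close enough to $a/b$ and all sufficiently small $E\in\Sigma(\alpha,v)$.
\begin{enumerate}
\item If $t\equiv0$, then $v-E$ is subcritical.
\item If $t(x)=T\cos2\pi bx$, with $T>16$ and $e^{\pi bh/2}\ge2$, then $v-E$ is supercritical.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $y_0=h/4$. In case (i) the square of the monodromy is $-I$ in the whole strip, so $L(a/b,v,y_0)=0$. By (F1), $L(\alpha,v-E,y_0)<2\pi y_0$ for nearby $(\alpha,E)$. The function $y\mapsto L(\alpha,v-E,y)$ is nonnegative, even and convex. Its right slope at $0$ thus lies in $[0,2\pi)$, and vanishes by (F3). So the function is constant near $0$. The constant is zero by (F2) and (F3).

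In case (ii), let $y\in\{y_0,2y_0\}$. On the line $\Im z=y$ we have $\frac38\le|t|/(Te^{2\pi by})\le\frac58$. The spectral radius differs from $|t|$ by at most $1$, so
\[
 \tfrac14Te^{2\pi by}\le\varrho(G_{a/b,v}(0,x+iy))\le Te^{2\pi by}.
\]
The two complexified cocycles are therefore uniformly hyperbolic, and
\[
 2L(a/b,v,y_0)-L(a/b,v,2y_0)\ge b^{-1}\log(T/16)>0 .
\]
By (F1) the left side stays positive for nearby $(\alpha,E)$. By convexity it is a lower bound for $L(\alpha,v-E)$.
\end{proof}

\section{Prescribing the discriminant near a well}\label{sec:blocks}

\begin{definition}
A pair $(p/q,v)$, with $v$ real-analytic, is a \emph{well} if $|\Delta_{p/q,v}(0,x)|\ge2$ for all real $x$, with equality exactly on one coset $x_0+q^{-1}\Z$.
\end{definition}

Throughout this section $(p/q,v)$ is a well. We choose $\alpha_n=p_n/q_n$ with $qp_n-pq_n=1$ and $q_n\to+\infty$. Then $\alpha_n\to p/q$ and $q\alpha_n\equiv1/q_n \pmod 1$. We abbreviate $G=G_{p/q,v}$, $G_n=G_{\alpha_n,v}$ and $\Delta_n=\Delta_{\alpha_n,v}$, and put
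\[
 \ell(E,y)=\int_0^{1/q}\log\varrho(G(E,x+iy))\,dx,\qquad \ell=\ell(0,0).
\]
The function $\ell(E,y)$ is continuous, and $\ell>0$.

\begin{proposition}[Analytic blocks]\label{prop:blocks}
There is $h\in(0,\ell/24]$, with $v\in C^\omega_{2h}$, that has the following property. Let $T_n\in C^\omega_h$ have period $1/q_n$ and satisfy $\|T_n\|_h\le e^{(\ell-5h)q_n}$. Then for large $n$ there are $w_n\in C^\omega_h$ such that
\[
 \Delta_{\alpha_n,v+w_n}(0,\cdot)=T_n,\qquad \|w_n\|_h\longrightarrow0 .
\]
\end{proposition}

\subsection{The loss in a thin strip}

\begin{lemma}\label{lem:loss}
We have $\ell(0,y)\le\ell+Cy^2$ for small $|y|$.
\end{lemma}
\begin{proof}
Let $\varsigma=\pm1$ be the sign of $t=\Delta_{p/q,v}(0,\cdot)$. The function $\varsigma t-2$ is real-analytic and nonnegative, so its zeros have even order. It therefore equals $4g^2$, where $g$ is real-analytic on $\R$ and has period $2$. The function $\kappa=2\operatorname{arsinh}g$ extends holomorphically to a strip, where $\varsigma t=2\cosh\kappa$. Thus $\log\varrho(G(0,z))=|\Re\kappa(z)|$. Since $\kappa$ is real on $\R$, we have $\Re\kappa(x+iy)=\kappa(x)+O(y^2)$.
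\end{proof}

Now fix $0<h\le\ell/24$ so small that $v$ is holomorphic near the strip $|\Im z|\le2h$ and
\begin{equation}\label{eq:h}
 \ell(0,y)\le\ell+h/2\qquad(|y|\le2h).
\end{equation}

\begin{lemma}[Growth over one period]\label{lem:growth}
There are $r>0$ and $x_*\in\R$ such that, for all large $n$,
\begin{align}
 \|G_n(E,z)\|&\le e^{(\ell+h)q_n}&&(E\in\C,\ |E|\le r,\ |\Im z|\le2h),\label{eq:upper}\\
 \|G_n(E,x_*)\|&\ge e^{(\ell-h)q_n}&&(E\in\R,\ |E|\le r).\label{eq:lower}
\end{align}
\end{lemma}

The proof is in Appendix~\ref{app:slow}. The lower bound is the place where the uniqueness of the coset matters: an orbit of $\alpha_n$ leaves the hyperbolic region only once per period, and only for a short time.

\subsection{Construction of the blocks}

\begin{proof}[Proof of Proposition~\ref{prop:blocks}]
Put $P_n(E)=\Delta_n(E,x_*)$.

\smallskip\noindent\emph{A zero near the origin.}
The zeros of $P_n$ are the eigenvalues of $H_{\alpha_n,v,x_*}$ on the sequences with $u(j+q_n)=iu(j)$. This is a Hermitian matrix of size $q_n$. Since $0$ lies in the spectrum of $H_{p/q,v,x_0}$, for each $\delta>0$ there is a finitely supported unit vector $u$ with $\|H_{p/q,v,x_0}u\|<\delta$. Choose $j_n$ so that $x_*+j_n\alpha_n\to x_0$ in $\T$. Then
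\[
 v(x_*+(j_n+j)\alpha_n)\longrightarrow v(x_0+jp/q)\qquad\text{for each fixed }j.
\]
For large $n$, the translate of $u$ by $j_n$ is supported well within one period. It gives a unit vector whose image under the Hermitian matrix has norm less than $2\delta$. Hence $P_n$ has a real zero $E_n$ with $E_n\to0$.

\smallskip\noindent\emph{The size of the linear term.}
Lemma~\ref{lem:derivative} and \eqref{eq:lower} give $|P_n'(E_n)|\ge\frac12e^{(\ell-h)q_n}$. By \eqref{eq:upper} and Cauchy's inequality, $|P_n''|\le Ce^{(\ell+h)q_n}$ for $|E|\le r/2$. On the circle $\Gamma_n=\{|E-E_n|=e^{-3hq_n}\}$ we therefore have
\begin{equation}\label{eq:linear}
 |P_n'(E_n)(E-E_n)|\ge\tfrac12e^{(\ell-4h)q_n},\qquad
 |P_n(E)-P_n'(E_n)(E-E_n)|\le Ce^{(\ell-5h)q_n}.
\end{equation}

\smallskip\noindent\emph{The gain from the second scale.}
For $|E|\le r$, expand $\Delta_n(E,z)$ in powers of $e^{2\pi iq_nz}$. By \eqref{eq:upper}, the $k$-th coefficient is at most $2e^{(\ell+h)q_n}e^{-4\pi|k|hq_n}$ in modulus. Since $2\pi-1>5$, it follows that
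\begin{equation}\label{eq:chambers}
 |\Delta_n(E,z)-P_n(E)|\le Ce^{(\ell+h-2\pi h)q_n}\le Ce^{(\ell-5h)q_n}\qquad(|\Im z|\le h).
\end{equation}

\smallskip\noindent\emph{Solving for the energy.}
Let $n$ be large and $|\Im z|\le h$. By \eqref{eq:linear}, \eqref{eq:chambers} and Rouch\'e's theorem, the equation $\Delta_n(E,z)=T_n(z)$ has exactly one solution $E=-w_n(z)$ inside $\Gamma_n$. The residue formula shows that $w_n$ is continuous on the closed strip and holomorphic inside it. By uniqueness, $w_n$ is real on $\R$ and has period $1/q_n$. Finally, $\|w_n\|_h\le|E_n|+e^{-3hq_n}\to0$, and \eqref{eq:shift} gives the required discriminant.
\end{proof}

\section{Density at generic frequencies}\label{sec:density}

Fix an admissible space $\X$.

\begin{lemma}[Density of wells]\label{lem:wells}
If $v\in\NN_\alpha$, then $(\alpha,v)$ is a limit of wells in $\T\times\X$.
\end{lemma}
\begin{proof}
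All the approximations below can be made arbitrarily close. Choose an irrational $\alpha_1$ near $\alpha$. Approximate $v$ by a trigonometric polynomial and apply (F4). This gives $v_1\in C^\omega_1$, near $v$ in $\X$, with $L(\alpha_1,v_1)>0$. By (F5), there are $\alpha_2$ near $\alpha_1$ and a small $E_1$ such that $0\notin\Sigma(\alpha_2,v_2)$, where $v_2=v_1-E_1$. By (F2) we may take $\alpha_2=p/q$ rational.

Let $E_0$ be a point of $\Sigma(p/q,v_2)$ nearest to $0$. It is small, by (F2) and because $0\in\Sigma(\alpha,v)$. Suppose that $E_0>0$; the other case is symmetric. Put $v_3=v_2-E_0$. Then $|\Delta_{p/q,v_3}(E,x)|>2$ for $-E_0\le E<0$ and all real $x$, while $|\Delta_{p/q,v_3}(0,x_0)|=2$ for some $x_0$. Let
\[
 w(x)=\varepsilon\bigl(1-\cos2\pi q(x-x_0)\bigr),\qquad 0<2\varepsilon<E_0 .
\]
By \eqref{eq:shift}, the pair $(p/q,v_3+w)$ is a well. Taking $\varepsilon$ small completes the proof.
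\end{proof}

For an open set $\mathcal U\subset\X$, let $F(\mathcal U)=\{\alpha:\NN_\alpha\cap\mathcal U\ne\emptyset\}$. Let $O^-(\mathcal U)$ be the union of the open intervals $I$ such that, for every irrational $\alpha\in I$, the set $\mathcal U$ contains a potential that is subcritical for $\alpha$. Define $O^+(\mathcal U)$ in the same way with supercritical potentials.

\begin{proposition}\label{prop:open}
The closure of each of the sets $O^\pm(\mathcal U)$ contains $F(\mathcal U)$.
\end{proposition}
\begin{proof}
Let $\alpha\in F(\mathcal U)$. By Lemma~\ref{lem:wells} there is a well $(p/q,v)$ with $v\in\mathcal U$ and $p/q$ arbitrarily close to $\alpha$. Apply Proposition~\ref{prop:blocks} with
\[
 T_n=0\qquad\text{or}\qquad T_n(x)=e^{\ell q_n/2}\cos2\pi q_nx .
\]
The second choice is allowed because $h\le\ell/24$ implies $\ell/2+2\pi h\le\ell-5h$. The space $C^\omega_h$ embeds continuously in $\X$, so $v+w_n\in\mathcal U$ for large $n$. Fix such an $n$, large enough for the hypotheses of Lemma~\ref{lem:stable}.

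Since $T_n$ has a real zero, $0\in\Sigma(\alpha_n,v+w_n)$. By (F2), for every $\alpha'$ near $\alpha_n$ there is $E(\alpha')\in\Sigma(\alpha',v+w_n)$, with $E(\alpha')\to0$ as $\alpha'\to\alpha_n$. For irrational $\alpha'$ close enough to $\alpha_n$, the potential $v+w_n-E(\alpha')$ lies in $\mathcal U$. By Lemma~\ref{lem:stable}, it is subcritical for the first choice of $T_n$ and supercritical for the second. Thus $\alpha_n\in O^-(\mathcal U)$ for the first choice, and $\alpha_n\in O^+(\mathcal U)$ for the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
The space $\X$ is separable and metrizable, so it has a countable basis of open sets $\mathcal U$. Let $\mathcal R$ consist of the irrational numbers that lie on the boundary of none of the corresponding open sets $O^\pm(\mathcal U)$. This is a dense $G_\delta$ set. Suppose that $\alpha\in\mathcal R$ and that a basic set $\mathcal U$ meets $\NN_\alpha$. By Proposition~\ref{prop:open}, $\alpha$ lies in the closure of both sets $O^\pm(\mathcal U)$, and hence in both sets.
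\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BM}]
By (F1), the exponent is continuous where it vanishes and where the cocycle is uniformly hyperbolic. At any other $v$ we have $v\in\NN_\alpha$ and $L(\alpha,v)>0$, and $v$ is a limit of subcritical potentials. This proves (i).

For (ii), let $I$ be an open interval with rational endpoints and let $k\ge1$. Let $\mathcal O_{I,k}$ be the set of $v\in\X$ such that $L(\alpha,v-E)<1/k$ for some $E\in I\cap\Sigma(\alpha,v)$. It is open by (F1) and (F2). By Theorem~\ref{thm:density}, its closure contains every $v$ whose spectrum meets $I$. The potentials lying on the boundary of no $\mathcal O_{I,k}$ form a dense $G_\delta$ set. For each of them, $\{E:L(\alpha,v-E)<1/k\}$ meets $\Sigma(\alpha,v)$ in a relatively open dense set. Now intersect over $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
Take $\X=\X_M$ and $\alpha\in\mathcal R$. For (i), the bound $L\ge\log\lambda$ is due to Herman \cite{Herman}, and we apply Theorem~\ref{thm:density} to $v-E\in\NN_\alpha$. For (ii), choose a nonconstant $v$ such that every $\lambda v$, $\lambda=1,2,\dots$, lies in the dense $G_\delta$ set of Corollary~\ref{cor:BM}(ii). For (iii), apply Theorem~\ref{thm:density} to the constant potential $-E\in\NN_\alpha$.

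It remains to see that a nonuniformly hyperbolic cocycle is not $C^0$-almost reducible. Suppose that its conjugates converge to a constant. If the constant is hyperbolic, the cocycle is uniformly hyperbolic by (F1). Otherwise its exponent vanishes, by upper semicontinuity. Both cases are excluded.
\end{proof}

\section{A staircase weight}\label{sec:stair}

The next lemma is a qualitative form of the staircase construction of \cite[\S4]{BK}. The quotient $M_k/M_{k-1}$ rises to accommodate one block, and then stays constant long enough to ensure quasianalyticity.

\begin{lemma}\label{lem:stair}
Let $f_n$ be real-analytic, possibly matrix-valued, functions on $\T$ that tend to $0$ in $C^\infty$. Then there are a quasianalytic weight $M$ and a subsequence with $\|f_{n_j}\|_M\le2^{-j}$.
\end{lemma}
\begin{proof}
Start with $n_0=0$, $r_1=0$ and $M_0=m_0=1$. Suppose that $M_k$ is defined for $k\le r_j$, with quotients at most $m_{j-1}$. Choose $n_j>n_{j-1}$ such that $\|f_{n_j}^{(k)}\|_\infty\le2^{-j}k!M_k$ for $k\le r_j$. By analyticity there is $B\ge1$ with $\|f_{n_j}^{(k)}\|_\infty\le k!B^{k+1}$ for all $k$. Put $m_j=m_{j-1}+2^jB^{r_j+2}$, and set
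\[
 M_k=m_jM_{k-1}\qquad(r_j<k\le r_{j+1}),
\]
where $r_{j+1}$ is so large that $\sum_{r_j<k\le r_{j+1}}(km_j)^{-1}\ge1$. The quotients are nondecreasing, and each plateau contributes at least $1$ to the series in Definition~\ref{def:weight}. For every $k>r_j$ we have $M_k\ge m_j^{k-r_j}\ge2^jB^{k+1}$. Hence $\|f_{n_j}\|_M\le2^{-j}$.
\end{proof}

\section{Failure of almost reducibility at every Liouville frequency}\label{sec:liouville}

\subsection{The cutoff model and its Gaussian replacement}
We first work over a small rotation $y\mapsto y+\varepsilon$. Put $K=(\log\varepsilon)^2$ and $f(\xi)=E+200\cos2\pi\xi$, where $E\in[-210,210]$. Define
\[
 Y_1=\frac\pi2\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
 Y_4=-Y_2=K\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
 Y_3(\xi)=e^{-2K}f(\xi)\begin{pmatrix}0&1\\0&0\end{pmatrix}.
\]
We regard all four as $1$-periodic functions of $\xi$. The diagonal factors amplify the very small matrix $Y_3$:
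\begin{equation}\label{eq:model}
 e^{Y_4}e^{Y_3(\xi)}e^{Y_2}e^{Y_1}=\begin{pmatrix}f(\xi)&-1\\1&0\end{pmatrix}.
\end{equation}
We spread each factor over many steps of the rotation. For a step-like function $\Theta$, put $\chi(y)=\Theta(y+\varepsilon)-\Theta(y)$ and
\begin{equation}\label{eq:block}
 \mathcal A_{\varepsilon,E}(y)=\exp X(y),\qquad
 X(y)=\sum_{m\in\Z}\sum_{i=1}^4\chi\Bigl(y-m-\frac i5\Bigr)\,Y_i\Bigl(\frac{y-m}\varepsilon\Bigr).
\end{equation}
Suppose $\Theta$ were a smooth cutoff, rising from $0$ to $1$ on a short interval. Then one turn around the circle would produce exactly \eqref{eq:model}. We use instead the entire function
\[
 \Theta(y)=\pi^{-1/2}\int_{-\infty}^{Ky}e^{-s^2}\,ds .
\]
Then $\mathcal A_{\varepsilon,E}$ is entire, has period $1$, and takes values in $\SL_2(\R)$ on $\R$.

For $0\le\Re y<\varepsilon$, let $n(y)$ be the least integer with $\Re y+n(y)\varepsilon\ge1$. The \emph{passage matrix} $\Pi_E(y)$ is the $n(y)$-th iterate of $(\varepsilon,\mathcal A_{\varepsilon,E})$ at $y$.

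\begin{lemma}[Gaussian blocks]\label{lem:gauss}
There is $c>0$ such that, as $\varepsilon\to0$ and uniformly in $E$,
\begin{equation}\label{eq:passage}
 \Pi_E(y)=\begin{pmatrix}f(y/\varepsilon)&-1\\1&0\end{pmatrix}+O(e^{-cK^2})\qquad(|\Im y|\le2\varepsilon).
\end{equation}
Moreover, $\|\mathcal A_{\varepsilon,E}-I\|_{C^r(\T)}\le C_r\varepsilon^{1/2}$ for every $r$.
\end{lemma}

The proof is in Appendix~\ref{app:gauss}. Positivity of the exponent is not an open condition in $C^\infty$. This is why we need \eqref{eq:passage} off the real axis.

\subsection{Nonuniform hyperbolicity}

\begin{proposition}\label{prop:NUH}
For every small $\varepsilon>0$ there is $E\in[-210,210]$ such that $(\varepsilon,\mathcal A_{\varepsilon,E})$ is nonuniformly hyperbolic.
\end{proposition}
\begin{proof}
Let $\mathcal C=\{u:|u_2|\le|u_1|\}$. Suppose that a matrix has upper left entry $a$, with $|a|\ge6$, and that its other entries have modulus at most $2$. Then it preserves $\mathcal C$, and on $\mathcal C$ it multiplies $u_1$ by a number within distance $2$ of $a$.

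\smallskip\noindent\emph{The exponent is positive for every $E$.}
Let $L(y)$ be the exponent on the horizontal line of height $y$, and let $\tau\in\{1,2\}$. For $\Im\xi=\tau$, the modulus of $f(\xi)$ is within $211$ of $100e^{2\pi\tau}$. By \eqref{eq:passage}, a product of $k$ passage matrices at height $\tau\varepsilon$ thus has norm between $(50e^{2\pi\tau})^k$ and $(200e^{2\pi\tau})^k$. An orbit segment of length $n$ consists of $n\varepsilon+O(1)$ passages and a bounded number of further steps. Hence
\[
 \log50\le\varepsilon^{-1}L(\tau\varepsilon)-2\pi\tau\le\log200 .
\]
By convexity, $L(0)\ge2L(\varepsilon)-L(2\varepsilon)\ge\varepsilon\log(50^2/200)>0$.

\smallskip\noindent\emph{Uniform hyperbolicity fails for some $E$.}
Suppose that it holds for all $E\in[-210,210]$. By (F1), the unstable direction is spanned by a unit vector $u_E(y)$ that is continuous on $[-210,210]\times[0,\varepsilon]$. Put $y'=n(0)\varepsilon-1\in[0,\varepsilon)$. By invariance,
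\[
 \Pi_E(0)u_E(0)=c_E\,u_E(y'),
\]
where $c_E$ is continuous and nonzero. In particular, $c_E$ has constant sign.

Now take $E=\pm210$, so that $\pm f\ge10$ on $\R$. All real passage matrices then preserve $\mathcal C$. For $y\in[0,\varepsilon)$, the direction of $u_E(y)$ is the limit of the images, under longer and longer products of passage matrices, of directions that stay away from the stable one. Such directions can be chosen in $\mathcal C$. Thus $u_E(y)\in\mathcal C$, and the first coordinate of $u_E(y)$ keeps one sign on $[0,\varepsilon)$. The matrix $\Pi_E(0)$ multiplies the first coordinate of $u_E(0)$ by a number with the sign of $E$. So $c_{210}>0>c_{-210}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
Since $\alpha$ is Liouville, there are integers $q_n$, with $|q_n|\ge2$, such that $q_n\alpha\equiv\varepsilon_n\pmod1$ and $0<\varepsilon_n\le|q_n|^{-n}$. For large $n$ take $E_n$ from Proposition~\ref{prop:NUH}, and put
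\[
 A^{(n)}(x)=\mathcal A_{\varepsilon_n,E_n}(q_nx).
\]
The iterates of $(\alpha,A^{(n)})$ at $x$ are those of $(\varepsilon_n,\mathcal A_{\varepsilon_n,E_n})$ at $q_nx$. Hence $(\alpha,A^{(n)})$ is nonuniformly hyperbolic. By Lemma~\ref{lem:gauss},
\[
 \|A^{(n)}-I\|_{C^r}\le C_r|q_n|^{r-n/2}\longrightarrow0\qquad\text{for every }r.
\]
Apply Lemma~\ref{lem:stair} to $A^{(n)}-I$ and pass to the subsequence.
\end{proof}

\appendix

\section{Slowly varying products}\label{app:slow}

\begin{proof}[Proof of Lemma~\ref{lem:growth}]
Let $\widetilde G_n(E,z)$ be the $q$-th iterate of $(\alpha_n,S_{v-E})$ at $z$. It converges to $G(E,z)$ uniformly for $|E|\le1$ and $|\Im z|\le2h$. Since $q\alpha_n\equiv1/q_n$, we have
\[
 G_n(E,z)=R\;\widetilde G_n\Bigl(E,z+\frac{N-1}{q_n}\Bigr)\cdots\widetilde G_n\Bigl(E,z+\frac1{q_n}\Bigr)\widetilde G_n(E,z),\qquad N=\lfloor q_n/q\rfloor,
\]
where $R$ is a product of fewer than $q$ transfer matrices.

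\smallskip\noindent\emph{Upper bound.}
Fix $m$ and group the factors $m$ at a time. The $j$-th group equals $G(E,z+jm/q_n)^m+o(1)$, and these matrices have norm at least $1$. Comparison with a Riemann sum gives, uniformly in $(E,z)$,
\[
 \frac1{q_n}\log\|G_n(E,z)\|\le\frac1m\int_0^{1/q}\log\|G(E,z+s)^m\|\,ds+o(1).
\]
On a bounded subset of $\SL_2(\C)$, unitary triangularization gives $\|G^m\|\le Cm\varrho(G)^m$. Also $\varrho(G(E,z))$ has period $1/q$ in $z$. The right side is therefore at most $\ell(E,\Im z)+m^{-1}\log(Cm)+o(1)$. By \eqref{eq:h} and continuity, $\ell(E,y)\le\ell+3h/4$ for $|y|\le2h$ and $|E|\le r$, if $r$ is small. Taking $m$ large, and then $n$ large, proves \eqref{eq:upper}.

\smallskip\noindent\emph{Lower bound.}
Let $\Lambda$ bound $\|S_{v-E}(x)\|$ for real $x$ and $|E|\le1$. Choose $\delta>0$ so small that the interval $I=[x_0+\delta,x_0+1/q-\delta]$ satisfies
\[
 \int_I\log\varrho(G(0,x))\,dx-2q\delta\log\Lambda>\ell-h/2 .
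\]
Decrease $r$ so that this inequality holds with $G(E,x)$ in place of $G(0,x)$, and so that $G(E,x)$ is hyperbolic, for all real $|E|\le r$ and $x\in I$. On this compact rectangle choose a continuous $P(E,x)\in\SL_2(\R)$ with $P^{-1}GP=\pm\operatorname{diag}(\varrho,\varrho^{-1})$, where $\varrho=\varrho(G(E,x))$.

Put $x_*=x_0+\delta$ and $s_j=x_*+j/q_n$. As long as $s_{j+1}\in I$,
\[
 P(E,s_{j+1})^{-1}\,\widetilde G_n(E,s_j)\,P(E,s_j)=\pm\operatorname{diag}(\varrho_j,\varrho_j^{-1})+o(1),\qquad\varrho_j=\varrho(G(E,s_j)).
\]
The numbers $\varrho_j$ are bounded away from $1$. For large $n$ these matrices therefore preserve the cone $|u_2|\le|u_1|$, and on it they multiply $|u_1|$ by at least $\varrho_j-o(1)$. The product $U$ of the corresponding factors $\widetilde G_n(E,s_j)$ thus satisfies
\[
 \frac1{q_n}\log\|U\|\ge\int_I\log\varrho(G(E,x))\,dx-o(1).
\]
Finally, $G_n(E,x_*)=BU$, where $B$ is a product of $2q\delta q_n+O(1)$ transfer matrices. Since $\|BU\|\ge\|U\|/\|B\|$ in $\SL_2(\R)$, we obtain \eqref{eq:lower}.
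\end{proof}

\section{Estimates for the Gaussian blocks}\label{app:gauss}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
Let $\varepsilon$ be small, so that $2\varepsilon\le1/K$. The constant $c>0$ may decrease from line to line. We have $\chi(y)=K\pi^{-1/2}\int_0^\varepsilon e^{-K^2(y+s)^2}ds$, and hence
\begin{equation}\label{eq:chi}
 |\chi(y)|\le C\varepsilon K\,e^{-K^2(\Re y)^2/2}\qquad(|\Im y|\le1/K).
\end{equation}
In the same strip, $\Theta(y)=O(e^{-cK^2})$ for $\Re y\le-1/20$, and $\Theta(y)=1+O(e^{-cK^2})$ for $\Re y\ge1/20$. Also $\|Y_i(\xi)\|\le CK$ for $|\Im\xi|\le2$.

\smallskip\noindent\emph{The passage matrix.}
Cut the orbit $y_j=y+j\varepsilon$, $0\le j<n(y)$, into four consecutive parts at the real parts $3/10$, $5/10$ and $7/10$. In the $i$-th part, every centre $m+i'/5$ other than $i/5$ is at distance at least $1/10$ from $\Re y_j$. Moreover $Y_i(y_j/\varepsilon)=Y_i(y/\varepsilon)$, by periodicity. So \eqref{eq:chi} gives
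\[
 X(y_j)=X_j'+O(e^{-cK^2}),\qquad X_j'=\chi(y_j-i/5)\,Y_i(y/\varepsilon).
\]
By \eqref{eq:chi}, both $\sum_j\|X(y_j)\|$ and $\sum_j\|X_j'\|$ are at most $CK$. Replacing every $X(y_j)$ by $X_j'$ therefore changes the product by at most
\[
 Ce^{CK}\varepsilon^{-1}e^{-cK^2}=Ce^{CK+\sqrt K-cK^2}.
\]
Within the $i$-th part the matrices $X_j'$ commute, and their coefficients $\chi(y_j-i/5)$ telescope to $1+O(e^{-cK^2})$. The modified product is thus the left side of \eqref{eq:model} at $\xi=y/\varepsilon$, up to an error $O(e^{CK-cK^2})$. This proves \eqref{eq:passage}.

\smallskip\noindent\emph{Derivatives.}
Cauchy's inequality on discs of radius $1/K$, together with \eqref{eq:chi}, gives $|\chi^{(r)}(y)|\le C_r\varepsilon K^{r+1}e^{-K^2y^2/4}$ on $\R$. The $r$-th derivative of $Y_3((y-m)/\varepsilon)$ is at most $C_re^{-2K}\varepsilon^{-r}$, which is bounded as $\varepsilon\to0$. Leibniz's formula now yields $\|X\|_{C^r}\le C_r\varepsilon K^{r+2}\le C_r'\varepsilon^{1/2}$. The same bound follows for $\exp X-I$.
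\end{proof}

\begin{thebibliography}{99}
\bibitem{Av11} A.~Avila, \emph{Density of positive Lyapunov exponents for $\SL(2,\R)$-cocycles}, J. Amer. Math. Soc. 24 (2011), 999--1014.
\bibitem{Av15} A.~Avila, \emph{Global theory of one-frequency Schr\"odinger operators}, Acta Math. 215 (2015), 1--54.
\bibitem{AJS} A.~Avila, S.~Jitomirskaya and C.~Sadel, \emph{Complex one-frequency cocycles}, J. Eur. Math. Soc. 16 (2014), 1915--1935.
\bibitem{AS} J.~Avron and B.~Simon, \emph{Almost periodic Schr\"odinger operators II. The integrated density of states}, Duke Math. J. 50 (1983), 369--391.
\bibitem{BK} A.~Belotto da Silva and A.~Kiro, \emph{Division and noetherianity in quasianalytic Denjoy--Carleman classes}, arXiv:2610.40265.
\bibitem{Bochi} J.~Bochi, \emph{Genericity of zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 22 (2002), 1667--1696.
\bibitem{Bourgain} J.~Bourgain, \emph{Green's function estimates for lattice Schr\"odinger operators and applications}, Ann. of Math. Stud. 158, Princeton, 2005.
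\bibitem{BJ} J.~Bourgain and S.~Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. 108 (2002), 1203--1218.
\bibitem{CCYZ} A.~Cai, C.~Chavaudret, J.~You and Q.~Zhou, \emph{Sharp H\"older continuity of the Lyapunov exponent of finitely differentiable quasi-periodic cocycles}, Math. Z. 291 (2019), 931--958.
\bibitem{CGYZ} H.~Cheng, L.~Ge, J.~You and Q.~Zhou, \emph{Global rigidity for ultra-differentiable quasiperiodic cocycles and its spectral applications}, Adv. Math. 409 (2022).
\bibitem{Elliott} G.~Elliott, \emph{Gaps in the spectrum of an almost periodic Schr\"odinger operator}, C. R. Math. Rep. Acad. Sci. Canada 4 (1982), 255--259.
\bibitem{FK} B.~Fayad and R.~Krikorian, \emph{Some questions around quasi-periodic dynamics}, Proc. ICM 2018; arXiv:1809.10375.
\bibitem{Furman} A.~Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997), 797--815.
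\bibitem{GWYZ} L.~Ge, Y.~Wang, J.~You and X.~Zhao, \emph{Transition space for the continuity of the Lyapunov exponent of quasiperiodic Schr\"odinger cocycles}, preprint, 2021.
\bibitem{GS} M.~Goldstein and W.~Schlag, \emph{On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations}, Ann. of Math. 173 (2011), 337--475.
\bibitem{HS} B.~Helffer and J.~Sj\"ostrand, \emph{Analyse semi-classique pour l'\'equation de Harper II}, M\'em. Soc. Math. France 40 (1990).
\bibitem{Herman} M.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983), 453--502.
\bibitem{HY} X.~Hou and J.~You, \emph{Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems}, Invent. Math. 190 (2012), 209--260.
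\bibitem{JKS} S.~Jitomirskaya, D.~Koslover and M.~Schulteis, \emph{Continuity of the Lyapunov exponent for analytic quasiperiodic cocycles}, Ergodic Theory Dynam. Systems 29 (2009), 1881--1905.
\bibitem{JM} S.~Jitomirskaya and C.~Marx, \emph{Analytic quasi-periodic Schr\"odinger operators and rational frequency approximants}, Geom. Funct. Anal. 22 (2012), 1407--1443.
\bibitem{Johnson} R.~Johnson, \emph{Exponential dichotomy, rotation number, and linear differential operators with bounded coefficients}, J. Differential Equations 61 (1986), 54--78.
\bibitem{Klein} S.~Klein, \emph{Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function}, J. Funct. Anal. 218 (2005), 255--292.
\bibitem{SS} E.~Sorets and T.~Spencer, \emph{Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials}, Comm. Math. Phys. 142 (1991), 543--566.
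\bibitem{WY13} Y.~Wang and J.~You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. 162 (2013), 2363--2412.
\bibitem{WY18} Y.~Wang and J.~You, \emph{The set of smooth quasi-periodic Schr\"odinger cocycles with positive Lyapunov exponent is not open}, Comm. Math. Phys. 362 (2018), 801--826.
\bibitem{WZ} Y.~Wang and Z.~Zhang, \emph{Uniform positivity and continuity of Lyapunov exponents for a class of $C^2$ quasiperiodic Schr\"odinger cocycles}, J. Funct. Anal. 268 (2015), 2525--2585.
\bibitem{YZ} J.~You and Q.~Zhou, \emph{Embedding of analytic quasi-periodic cocycles into analytic quasi-periodic linear systems and its applications}, Comm. Math. Phys. 323 (2013), 975--1005.
\end{thebibliography}
\end{document}
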